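\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\sss}{(S^2\times S^2)}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Exotic $\R^4$'s that distinguish closed $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct infinitely many smooth structures on a closed, oriented, simply connected $4$-manifold, each of which contains an exotic $\R^4$ that embeds in none of the others. The same structures are distinguished by the $2$-component links that bound disjoint null-homologous disks in them. The obstruction is arithmetic. For every $n$ we find a smoothing of $\R^4$ whose presence in a closed $4$-manifold forces all Seiberg--Witten invariants to be divisible by $n$, without forcing them to vanish. It is obtained by surgery on a torus inside a smoothing of $\R^4$ that does force them to vanish.
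\end{abstract}
\maketitle

\section{Introduction}
A smooth structure on a closed $4$-manifold is usually recognized through its second homology, by means of basic classes or the genera of surfaces. An old problem is to recognize it instead from subsets that carry no homology. This goes back to Casson's proposal to detect an exotic $4$-sphere by slicing a knot in it (see~\cite{LP}). Two natural kinds of such subsets are open sets homeomorphic to $\R^4$, and null-homologous slice disks. A link in $S^3$ is called {\em H-slice} in a closed $4$-manifold $Z$ if it bounds disjoint, smooth, null-homologous disks in $Z-\Int B^4$.

Manolescu, Marengon and Piccirillo~\cite{MMP} were the first to distinguish an exotic pair by H-slicing. They showed that the right-handed trefoil is H-slice in $3\cp\#20\cpb$ but not in $K3\#\cpb$. Their obstruction says that a certain subset cannot occur when a gauge-theoretic invariant is nonzero, so it sorts smooth structures into two classes. This leaves the question of whether subsets with no homology can separate infinitely many smooth structures, or detect anything about the invariants beyond their non-vanishing. As far as we know this has remained open. We show that they can do both. Embeddings of $4$-manifolds are understood to be smooth and orientation-preserving.

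\begin{thm}\label{T:R4}
There are pairwise homeomorphic, closed, simply connected smooth $4$-manifolds $X_1,X_2,\ldots$ with $b^+>1$, and open subsets $R_n\subset X_n$ homeomorphic to $\R^4$, with the following properties.
\begin{enumerate}
\item The greatest common divisor of the Seiberg--Witten invariants of $X_n$ is $n$.
\item If $R_n$ embeds in a closed $4$-manifold $Z$ with $b_1=0$ and $b^+>1$, then $n$ divides every Seiberg--Witten invariant of $Z$. It is enough that a neighborhood of a certain compact set $K_n\subset R_n$ embeds.
\end{enumerate}
In particular, for primes $p$ and $q$, the exotic $\R^4$ $R_p$ embeds in $X_q$ if and only if $p=q$.
\end{thm}

There is a parallel statement for slice disks.

\begin{thm}\label{T:links}
The manifolds $X_n$ can be chosen so that there are also $2$-component links $L_n$ with the following properties. The link $L_n$ is H-slice in $X_n$. If it is H-slice in a closed $4$-manifold $Z$ with $b_1=0$ and $b^+>1$, then $n$ divides every Seiberg--Witten invariant of $Z$. In particular, for primes $p$ and $q$, the link $L_p$ is H-slice in $X_q$ if and only if $p=q$.
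\end{thm}

Our method needs both components, and we do not know whether knots would suffice in Theorem~\ref{T:links}.

The $X_n$ themselves are of a familiar kind. They are Fintushel--Stern link surgery manifolds~\cite{FS:knots}, related to each other by surgery on a null-homologous torus as in~\cite{FPS}. That such a torus can be topologically trivial was observed by Hoffman and Sunukjian~\cite{HS}. The new step is to enclose the torus in one topological ball together with a singular surface that kills the Seiberg--Witten invariants. The vanishing statement for that surface uses the simple type theorem, proved in the recent preprint~\cite{ST}. All other results that we quote are published.

In the last section we apply Theorem~\ref{T:R4} to Gompf's ordering of smoothings of $\R^4$, in which $R\le R'$ if every compact submanifold of $R$ embeds in $R'$. Gompf~\cite{Gompf:menagerie} found in this ordering a two-parameter family with the product order. We obtain infinitely many independent parameters.

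\begin{thm}\label{T:order}
To every set $S$ of primes one can assign a smoothing $R_S$ of $\R^4$, so that $R_S\le R_{S'}$ if and only if $S\subseteq S'$.
\end{thm}

\subsection{Divisibility and surgery on tori}\label{S:div}
Manifolds are oriented, and smooth unless we say otherwise. A {\em topological ball} in a $4$-manifold is a topologically embedded copy of $B^4$ with locally flat boundary. We write $\nu$ for a tubular neighborhood, and $E(m)$ for the simply connected elliptic surface with Euler characteristic $12m$ and no multiple fibers.

For a closed connected $Z$ with $b^+>1$, the Seiberg--Witten invariant is a function $\SW_Z\colon \operatorname{Spin}^c(Z)\to\Z$. Its value at $\s$ is the pairing of the moduli space, of dimension $d(\s)$, with $U^{d(\s)/2}$. It is zero if $d(\s)$ is odd or negative.

\begin{definition}
The {\em divisibility} $\dv(Z)\ge0$ is the greatest common divisor of the values of $\SW_Z$.
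\end{definition}

Thus $\dv(Z)=0$ means that $\SW_Z$ vanishes. By Taubes~\cite{Taubes}, $\dv(Z)=1$ if $Z$ is symplectic. By the blowup formula~\cite{FS:blowup}, $\dv(Z\#\cpb)=\dv(Z)$. We need two more facts.

\begin{theorem}[Simple type {\cite[Corollary 1.3]{ST}}]\label{T:simple}
If $Z$ is closed and connected with $b^+>1$, then $\SW_Z(\s)=0$ whenever $d(\s)>0$.
\end{theorem}

For the second, let $E$ be a compact $4$-manifold with $\partial E=T^3$ and $b^+(E)>1$. For a primitive class $\gamma\in H_1(\partial E)$, let $E(\gamma)$ be the result of attaching $T^2\times D^2$ so that $\partial D^2$ represents $\gamma$. We call $T^2\times 0$ the {\em core}. For a spin$^c$ structure $\ft$ on $E$ that is trivial on $\partial E$, let $F_\ft(\gamma)$ be the sum of $\SW_{E(\gamma)}(\s)$ over all extensions $\s$ of $\ft$.

\begin{theorem}[Morgan--Mrowka--Szab\'o {\cite{MMS}}]\label{T:MMS}
With suitable homology orientations, $F_\ft$ is the restriction of a homomorphism $H_1(\partial E)\to\Z$.
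\end{theorem}

We use it in the following form.

\begin{lemma}\label{L:divide}
Let $\mu,\lambda$ be part of a basis of $H_1(\partial E)$, and let $n\ge1$. Suppose that $\dv(E(\mu))=0$ and that the core of $E(\mu+n\lambda)$ is null-homologous. Then $n$ divides $\dv(E(\mu+n\lambda))$. If the core of $E(\mu+\lambda)$ is also null-homologous, then
$$
\dv(E(\mu+n\lambda))=n\cdot\dv(E(\mu+\lambda)).
$$
\end{lemma}
\begin{proof}
Suppose the core of $E(\gamma)$ is null-homologous. Then every spin$^c$ structure on $E(\gamma)$ is trivial on $\partial E$. It is also determined by its restriction to $E$, since two extensions differ by a multiple of the Poincar\'e dual of the core. So the values of $\SW_{E(\gamma)}$ are exactly the numbers $F_\ft(\gamma)$. As $F_\ft(\mu)=0$, Theorem~\ref{T:MMS} gives $F_\ft(\mu+n\lambda)=nF_\ft(\lambda)$, and both statements follow.
\end{proof}

\section{Constructing the examples}\label{S:construct}
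Here is the plan. Suppose that a closed manifold $X_0$ contains a subset $\Sigma$ that forces the Seiberg--Witten invariants of any ambient manifold to vanish. Suppose it also contains a null-homologous torus $T$ on which some surgery produces a symplectic manifold $X_1$. The torus necessarily meets $\Sigma$. Doing the surgery $n$ times over gives a manifold $X_n$ with $\dv(X_n)=n$. If $\Sigma\cup T$ lies in a topological ball, the surgery turns the interior of that ball into a smoothing $R_n$ of $\R^4$. Wherever $R_n$ is embedded we can undo the surgery inside it. Then $\Sigma$ reappears, and Lemma~\ref{L:divide} applies.

In this section we find $\Sigma$ and $T$. They are put into a common ball in Section~\ref{S:proof}.

\subsection{Surfaces that force vanishing}
By a {\em surface with cone points} in a $4$-manifold we mean a compact connected subset that is a smoothly embedded surface, except at finitely many points where it is the cone on a link in a smooth chart. Let $\Delta$ be $B^4$ with a $(-1)$-framed $2$-handle attached along the left-handed trefoil. Its spine, the union of the cone on the trefoil and the core of the handle, is a sphere with one cone point. Every neighborhood of the spine contains a copy of $\Delta$.

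\begin{definition}
A surface with cone points is {\em blocking} if, for each connected open neighborhood $V$ of it, $\Delta$ embeds in $V\#r\cpb$ for some $r\ge0$.
\end{definition}

The proof of the next lemma trades $\Delta$ for the $E_8$ plumbing, a device familiar from applications of Donaldson's theorem to knots~\cite{CG}. A mod $2$ obstruction of the same kind appears in~\cite{MMP}.

\begin{lemma}\label{L:block}
If a closed $4$-manifold $Z$ with $b_1=0$ and $b^+>1$ contains a blocking surface, then $\dv(Z)=0$.
\end{lemma}
\begin{proof}
Blowing up does not change the divisibility, so we may assume that $Z=\Delta\cup_P C$. Here $P=\partial\Delta$ is the Poincar\'e sphere, oriented as the boundary of the negative definite $E_8$ plumbing $\Delta'$. Put $Z'=\Delta'\cup_P C$. Given a spin$^c$ structure $\s$ on $Z$ with $d(\s)\ge0$ even, let $\s'$ be the one on $Z'$ that agrees with $\s$ on $C$ and is spin on $\Delta'$.

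We use monopole Floer homology with real coefficients~\cite{KM}. Since $P$ has positive scalar curvature, $\widehat{HM}(P)$ is a single tower, on which $U$ acts injectively with degree $-2$~\cite[\S36.1]{KM}. The manifolds $\Delta$ and $\Delta'$ are negative definite with $b_1=0$. Their punctured versions therefore induce isomorphisms on $\overline{HM}$ in each spin$^c$ structure~\cite[\S39.1]{KM}. Hence the relative invariants $x$ of $(\Delta,\s)$ and $x'$ of $(\Delta',\s')$ are nonzero in $\widehat{HM}(P)$.

Up to a common constant, the degree of each is $(c_1^2+b_2)/4$. This is $2$ for $x'$. For $x$ it is $-m(m+1)$, where $c_1(\s)$ takes the value $2m+1$ on a generator of $H_2(\Delta)$. So $x$ is a real multiple of $U^kx'$, where $k=1+m(m+1)/2\ge1$. Since $b^+(C)>1$, the gluing formula~\cite[\S\S3.5--3.6]{KM} shows that $\SW_Z(\s)$ is a real multiple of $\SW_{Z'}(\s')$, and $d(\s')=d(\s)+2k>0$. By Theorem~\ref{T:simple}, both are zero.
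\end{proof}

\begin{example}\label{E:trefoil}
A crossing change gives a null-homologous embedding of the $0$-trace of the left-handed trefoil in $\cp$; see~\cite[Example 2.3]{MMP}. The spine of this trace is blocking, because blowing up one of its smooth points produces the spine of $\Delta$. The complement of the trace is built from the exterior of a standard disk in $B^4$ by adding one $2$-handle. So its fundamental group is generated by a meridian, and it is $\Z$ because the spine is null-homologous.
\end{example}

\subsection{A blocking surface in a topological ball}
The surface in Example~\ref{E:trefoil} lies in no topological ball, since the trefoil is not topologically slice. For Theorem~\ref{T:R4} we need a different one.

\begin{proposition}\label{P:ball}
For some $\kappa$, there is a blocking surface in the interior of a topological ball in $\#\kappa\sss$.
\end{proposition}
\begin{proof}
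Let $M$ be the union of $\Delta$ and a contractible topological $4$-manifold along $P$~\cite{Freedman}. Form $M\#M$ using balls in the contractible pieces. This manifold is simply connected, with intersection form $2\langle-1\rangle$ and vanishing Kirby--Siebenmann invariant. It is therefore homeomorphic to $2\cpb$. Let $e_1,e_2\subset M\#M$ be the disjoint locally flat spheres corresponding to the exceptional curves, and let $\Sigma_0$ be the spine of one copy of $\Delta$.

By topological transversality~\cite[\S9.5]{FQ}, we may assume that the $e_i$ miss the cone point and meet a thin neighborhood of $\Sigma_0$ in finitely many normal disks. They have normal bundles that extend the product structure near these disks~\cite[\S9.3]{FQ}. Thus $\Sigma_0\cup e_1\cup e_2$ has a neighborhood obtained by plumbing a copy of $\Delta$ with two disk bundles of Euler number $-1$. Give it the smooth structure of the plumbing. Its complement is connected, and becomes noncompact when we delete a point. So by Quinn's theorem~\cite[\S8.2]{FQ} the smooth structure extends over $M\#M$ minus that point.

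Now $e_1$ and $e_2$ are smooth spheres of square $-1$. Blow them down to get a smooth manifold $R$. Restoring the deleted point gives a closed simply connected topological manifold with $H_2=0$, so $R$ is homeomorphic to $\R^4$. Near $e_i$, the set $\Sigma_0$ is a union of fibers of the normal bundle, and these blow down to complex lines through a point. Hence the image $\Sigma\subset R$ of $\Sigma_0$ is a surface with cone points. It is blocking, because the preimage of a neighborhood of $\Sigma$ is a blowup of that neighborhood containing $\Sigma_0$.

The rest is a standard argument (compare~\cite{Taylor}). Choose a topological ball $B_0\subset R$ with $\Sigma\subset\Int B_0$, and a compact connected smooth submanifold of $R$ with $B_0$ in its interior. The double of this submanifold is spin and has signature zero. Its fundamental group is generated by loops that miss $B_0$, and spin surgery on these makes it simply connected. By Wall~\cite{Wall}, connected sum with enough copies of $S^2\times S^2$, again away from $B_0$, turns it into $\#\kappa\sss$.
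\end{proof}

\subsection{A torus from the Borromean rings}
The $K3$ surface contains three disjoint nuclei $N_1,N_2,N_3$, belonging to three different elliptic fibrations. Their fibers $F_i\subset N_i$ are symplectic for a common symplectic form~\cite{GM,Gompf:symplectic,FS:knots}. Each $N_i$ is simply connected, has homology sphere boundary and the intersection form of $S^2\times S^2$, and contains a sphere meeting $F_i$ once. Each complement $K3-N_i$ is simply connected.

Choose $a\geq 1$ with $2a-1\ge\kappa$, and let $F$ be a regular fiber of $Y=E(a)\#\cpb$ that misses the exceptional sphere. Write the Borromean rings as $J\cup J_1\cup J_2$, and set
$$
Z_0=(Y-\nu F)\ \cup\ S^1\times\bigl(S^3-\nu(J_1\cup J_2)\bigr)\ \cup\ (K3-\nu F_1).
$$
As in~\cite{FS:knots}, the meridians of $F$ and $F_1$ are glued to the longitudes of $J_1$ and $J_2$. The fibers are glued to the products of $S^1$ with the meridians of $J_1$ and $J_2$.

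Let $T=S^1\times J$, and let $\mu,\lambda\subset\partial\nu T$ be the meridian and longitude of $J$. By {\em $1/k$ surgery} on $T$ we mean removing $\nu T$ and filling along $\mu+k\lambda$. Call the result $Z_k$. Its core is parallel to $S^1\times\lambda$. The knot $J$ has a Seifert surface that misses $J_1\cup J_2$. So both $\lambda$ and $S^1\times\lambda$ are null-homologous in $Z_0-\nu T$, and the core of every $Z_k$ is null-homologous. The nuclei $N_2$ and $N_3$ survive in every $Z_k$.

\begin{proposition}\label{P:family}
These manifolds have the following properties.
\begin{enumerate}
\item The groups $\pi_1(Z_0-T)$ and $\pi_1(Z_0-N_3-T)$ are infinite cyclic, generated by $\mu$.
\item $Z_1$ has a symplectic form for which $F_2$ and $F_3$ are symplectic.
\item $Z_0-(N_2\cup N_3)$ contains a punctured copy of $\cp\#\kappa\sss$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The manifolds $Y-\nu F$, $K3-\nu F_1$ and $K3-N_3-\nu F_1$ are simply connected. They kill the $S^1$ factor, together with the meridians and longitudes of $J_1$ and $J_2$. Killing the two meridians in the group of the Borromean rings leaves $\pi_1(S^3-J)=\Z$, in which the two longitudes are already trivial.

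(2) Surgery with coefficient $1$ on $J$ turns $J_1\cup J_2$ into a Whitehead link, which is fibered and has linking number zero. So $0$-surgery on that link gives a $3$-manifold $M$ that fibers over the circle, with the cores of the two surgery tori as sections. Then $S^1\times M$ is symplectic~\cite{Thurston}, and the products of $S^1$ with these sections are symplectic tori. The manifold $Z_1$ is the symplectic sum~\cite{Gompf:symplectic} of $S^1\times M$ with $Y$ and $K3$ along them.

(3) The link $J_1\cup J_2$ is trivial, so its exterior is the connected sum of two solid tori. The products of these with $S^1$ restore $\nu F$ and $\nu F_1$. Thus $Z_0$ is obtained from $Y$ and $K3$ by removing a neighborhood of a circle from each and gluing the boundaries. The circles are null-homotopic in $Y$ and in $N_1$ respectively. It follows that $Z_0\cong Y\#Q\#K3$, where $Q$ is an $S^2$-bundle over $S^2$ and the sum with $K3$ takes place inside $N_1$. Now $E(a)\#\cp\cong2a\cp\#(10a-1)\cpb$ by~\cite{Moishezon}, so
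$$
Y\#Q\cong E(a)\#\cp\#2\cpb\cong\cp\#(2a-1)\sss\#(8a+2)\cpb .\qedhere
$$
\end{proof}

\section{Proof of Theorem~\ref{T:R4}}\label{S:proof}
We begin with a standard fact about finger moves. Let $\Sigma$ be a surface with cone points, and let $T$ be an embedded surface that is transverse to $\Sigma$ and misses the cone points. A {\em finger move} of $T$ across $\Sigma$ pushes a small disk of $T$ along an arc from $T$ to $\Sigma$, creating two new intersection points. It changes $T$ by an isotopy supported near the arc.

\begin{lemma}\label{L:finger}
Let $T$ and $T'$ be isotopic closed surfaces in the interior of a $4$-manifold, each transverse to $\Sigma$. Then there are surfaces $T_1$ and $T_1'$, obtained from $T$ and $T'$ by finger moves across $\Sigma$, and a diffeomorphism $h$ of the $4$-manifold with $h(\Sigma)=\Sigma$ and $h(T_1')=T_1$.
\end{lemma}
\begin{proof}
Consider surfaces transverse to $\Sigma$, up to ambient isotopy preserving $\Sigma$. A generic isotopy from $T$ to $T'$ misses the cone points, and is transverse to $\Sigma$ except at finitely many tangencies. So $T$ and $T'$ are joined by a chain of finger moves and inverse finger moves. Two finger moves on the same surface can be made along disjoint arcs, and then they commute. Hence the relation of having a common descendant under finger moves is transitive, and the lemma follows by induction on the length of the chain.
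\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:R4}]
Let $W=Z_0-\Int N_3$, which is simply connected by Proposition~\ref{P:family}(1), and write $N=N_2$. By Propositions~\ref{P:ball} and~\ref{P:family}(3), there is a topological ball $B_0\subset W-N$ with a blocking surface $\Sigma$ in its interior. We may assume that $T$ is transverse to $\Sigma$. For $j\ge0$, put
$$
\widehat N=N\#j\sss,\qquad \widehat W=(W-N)\cup\widehat N .
$$

\smallskip\noindent
{\bf Step 1:} {\em For some $j$, the torus $T$ lies in a smooth ball in $\widehat W$.}

Let $T^u$ be an unknotted torus in a small ball in $W$. We compare $W-\nu T$ and $W-\nu T^u$. They have the same Euler characteristic and signature. Each has fundamental group $\Z$, generated by the meridian. Each contains the exceptional sphere of $Y$, so its universal cover is not spin. Both therefore have normal $1$-type $S^1\times BSO$.

Frame $T$ and $T^u$ so that push-offs of curves are null-homologous in their exteriors, and use these framings to identify $\nu T$ with $\nu T^u$. Together with the identity of $\partial W$, this identifies the boundaries of the two exteriors, compatibly with their classifying maps to $S^1$. By Kreck~\cite[Theorem 2]{Kreck}, the identification extends to a diffeomorphism after connected sum with copies of $S^2\times S^2$, provided the union of the two exteriors is null-bordant over $S^1$. It is, because $\Omega_4(S^1)\cong\Z$ is detected by the signature. Filling the tori back in gives $(\widehat W,T)\cong(\widehat W,T^u)$, which proves the claim. Fix such a $j$.

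\smallskip\noindent
{\bf Step 2:} {\em After an isotopy of $T$ in $W-N$, the set $\Sigma\cup T$ lies in the interior of a topological ball in $\widehat W$.}

By Step 1, $T$ is isotopic in $\widehat W$ to a torus $T'\subset\Int B_0-\Sigma$. Take $T_1$, $T_1'$ and $h$ from Lemma~\ref{L:finger}.

We can arrange that the finger moves producing $T_1'$ take place in $\Int B_0$. Indeed, $\widehat W-\Int B_0$ is simply connected, and the $3$-sphere along which it meets $B_0$ is connected. So the arc guiding the first move is homotopic to an arc in $\Int B_0$, in the complement of $\Sigma\cup T'$ and relative to a neighborhood of its ends. In dimension $4$ such a homotopy can be replaced by an isotopy. This extends to an ambient isotopy fixing $\Sigma\cup T'$, which we absorb into $h$. Repeat for the subsequent moves.

In the same way, the finger moves producing $T_1$ can be taken to lie in $W-N$, because $\widehat N$ is simply connected with connected boundary. Then $T_1$ is isotopic to $T$ in $W-N$, and
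$$
\Sigma\cup T_1=h(\Sigma\cup T_1')\subset\Int h(B_0).
$$
From now on we write $T$ for $T_1$, carrying $\mu$ and $\lambda$ along the isotopy. This does not change the manifolds $Z_k$.

\smallskip\noindent
{\bf Step 3:} {\em The connected sums can be replaced by a fiber sum.}

Choose $l$ with $4l>j$, and let $N^+$ be the fiber sum of $N$ with $E(2l)$ along $F_2$. It is simply connected and has the same boundary as $N$. Its intersection form is unimodular, with $b^+=4l+1$ and $b^-=20l+1$. This form is therefore the direct sum of the form of $\widehat N$ and a unimodular form of signature $-16l$. Realize the latter by a closed simply connected topological manifold $M$ with vanishing Kirby--Siebenmann invariant~\cite{Freedman}.

Compact simply connected topological $4$-manifolds bounded by a given homology sphere are classified, relative to the boundary, by the intersection form and the Kirby--Siebenmann invariant~\cite{Freedman,Boyer}. Hence $N^+$ is homeomorphic to $\widehat N\#M$ relative to the boundary. So there is a homeomorphism
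$$
W^+:=(W-N)\cup N^+\ \longrightarrow\ \widehat W\#M
$$
that is the identity on $W-N$.

The sum with $M$ is taken along a small ball in $\widehat N$. Since $\widehat W-(\Sigma\cup T)$ is connected, a homeomorphism of $\widehat W$ fixing $\Sigma\cup T$ moves $h(B_0)$ off this small ball. We obtain a topological ball
$$
B\subset\Int W^+\qquad\text{with}\qquad\Sigma\cup T\subset\Int B .
$$
We take $\nu T$ thin enough to lie in $\Int B$ as well.

\smallskip\noindent
{\bf Step 4:} {\em The manifolds $X_n$ and $R_n$.}

Let $X_0=W^+\cup N_3$, and let $X_k$ be the result of $1/k$ surgery on $T\subset X_0$. Thus $X_k$ is the fiber sum of $Z_k$ with $E(2l)$ along $F_2$. By Proposition~\ref{P:family}(2), $X_1$ is symplectic, so $\dv(X_1)=1$. Since $X_0$ contains $\Sigma$, Lemma~\ref{L:block} gives $\dv(X_0)=0$. By Lemma~\ref{L:divide}, $\dv(X_n)=n$.

Both $N$ and $N^+$ are simply connected, so $\pi_1(X_0-T)$ is still infinite cyclic, generated by $\mu$, and $\lambda$ is trivial in it. In particular $X_0$ is simply connected. Applying van Kampen's theorem along $\partial B$, first in $X_0$ and then in $X_0-T$, we find that $\pi_1(B-T)\to\pi_1(X_0-T)$ is an isomorphism. So $1/n$ surgery on $T\subset B$ produces a simply connected topological manifold $B_n$ with boundary $S^3$ and Euler characteristic $1$. By Freedman's theorem it is a ball. It follows that $X_n$ is homeomorphic to $X_0$, and that the open set $R_n=\Int B_n\subset X_n$ is homeomorphic to $\R^4$.

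It remains to prove (2). Choose a slightly smaller concentric ball $B'\subset\Int B$ that still contains $\Sigma\cup\nu T$ in its interior. Let $K_n\subset R_n$ be the result of the surgery on $B'$; it too is a topological ball. Suppose that a neighborhood of $K_n$ embeds in $Z$, and let $E\subset Z$ be the exterior of the core. Then $Z=E(\mu+n\lambda)$, and its core is null-homologous because it lies in $K_n$. The manifold $E(\mu)$ is obtained from $Z$ by replacing $K_n$ with $B'$. So it is homeomorphic to $Z$, and it contains the blocking surface $\Sigma$. By Lemma~\ref{L:block}, $\dv(E(\mu))=0$. By Lemma~\ref{L:divide}, $n$ divides $\dv(Z)$.
\end{proof}

\section{H-slice links}\label{S:links}
For Theorem~\ref{T:links} we do not need a topological ball, and the simpler surface of Example~\ref{E:trefoil} will do. The task instead is to remove the $1$-handles from a neighborhood of $\Sigma\cup T$, in a way that does not depend on $n$. Recall that a link is H-slice in $Z$ if and only if the $0$-trace of its mirror has an embedding in $Z$ that is zero on $H_2$.

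By Proposition~\ref{P:family}(3), $X_0$ has a $\cp$ summand. In this section $\Sigma$ denotes the sphere of Example~\ref{E:trefoil} in that summand, and $m$ denotes its meridian. The groups $\pi_1(X_0-\Sigma)$ and $\pi_1(X_0-T)$ are infinite cyclic, generated by $m$ and $\mu$.

\begin{lemma}\label{L:abelian}
After an isotopy of $T$, the surfaces $T$ and $\Sigma$ meet transversely in a nonempty set, and $\Gamma=\pi_1(X_0-(\Sigma\cup T))$ is abelian, generated by $\mu$ and $m$.
\end{lemma}
\begin{proof}
Make the surfaces transverse. The group $\Gamma$ is generated by finitely many conjugates $\mu_i$ of $\mu$ and $m_j$ of $m$. A finger move along a suitable arc adds the relation $[\mu_i,m_j]=1$~\cite{Casson}. Make one for each pair $(i,j)$.

The subgroups $\Gamma_T=\langle\mu_i\rangle$ and $\Gamma_\Sigma=\langle m_j\rangle$ now commute and generate $\Gamma$. So they are the normal closures of $\mu$ and $m$, and their intersection is central. The quotient of $\Gamma_T$ by this intersection is $\Gamma/\Gamma_\Sigma=\pi_1(X_0-T)$, which is cyclic. Hence $\Gamma_T$ is abelian. The same holds for $\Gamma_\Sigma$, and so for $\Gamma$.
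\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:links}]
Let $t$ be the number of points of $\Sigma\cap T$. A regular neighborhood of $\Sigma\cup T$ has the form
$$
G_0=\nu T\ \cup\ D\ \cup\ (\Sigma^\circ\times D^2).
$$
Here $D$ is a $4$-ball around the cone point, and $\Sigma^\circ$ is a planar surface with one boundary circle on $\partial D$ and $t$ boundary circles on $\partial\nu T$. Attaching $\Sigma^\circ\times D^2$ amounts to attaching $1$-handles $h_1,\ldots,h_t$ from $D$ to $\nu T$, followed by one $2$-handle. Let $G_n\subset X_n$ be the result of $1/n$ surgery on $T\subset G_0$. Its exterior $V$ does not depend on $n$, and $\pi_1(V)=\Gamma$.

We choose disjoint curves in $\partial V$ as follows. Let $c$ and $c'$ be copies of $S^1\times\mathrm{pt}$ and of $\lambda$, lying on two different parallel copies of the torus $S^1\times\lambda$ in $\partial\nu T$. For $2\le i\le t$, let $c_i$ run once over $h_1$ and once over $h_i$, closing up by arcs in $\partial D$ and $\partial\nu T$.

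All of these curves can be made null-homotopic in $V$. The curves $c$ and $c'$ are trivial in $\pi_1(X_0-T)$, so they represent powers of $m$. Correct them by band sums with small circles in $\partial\nu T$ that link $\partial\Sigma^\circ$. This does not change the isotopy class of $c\cup c'$ in the $3$-torus $\partial\nu T$. Correct each $c_i$ by adding multiples of $m$ and $\mu$ to its arc in $\partial\nu T$.

The curves now bound immersed disks in $V$. Blow up all $r$ double points and intersection points to get disjoint embedded disks in $V\#r\cpb$. The number $r$ does not depend on $n$. Let
$$
H_n\subset X_n\#r\cpb
$$
be the union of $G_n$ with neighborhoods of these disks, which we regard as $2$-handles.

\smallskip\noindent
{\bf Claim:} $H_n$ consists of a $0$-handle and two $2$-handles, and $H_2(H_n)\to H_2(X_n\#r\cpb)$ is zero.

\smallskip\noindent
{\bf Proof of claim:} For every $n$, the torus $S^1\times\lambda$ is parallel to the core of the surgery. So the handles on $c$ and $c'$ cancel the two $1$-handles of the new $T^2\times D^2$, leaving a $0$-handle and a $2$-handle. The handle $h_1$ cancels $D$, and the handle on $c_i$ cancels $h_i$. Only the $2$-handles of $T^2\times D^2$ and $\Sigma^\circ\times D^2$ remain.

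A basis of $H_2(H_n)$ is given by two cycles. One is the core, which is null-homologous in $X_n$. The other is $\Sigma^\circ$ closed up by a $2$-chain in $\partial\nu T$; such a chain exists because $\Sigma\cdot T=0$. This second cycle lies in $X_0-\nu T$. It is null-homologous in $X_0$, since $\Sigma$ and $T$ are. By the Mayer--Vietoris sequence, its class in $H_2(X_0-\nu T)$ comes from $H_2(\partial\nu T)$. So in $X_n$ it is a multiple of the core, and hence zero. This proves the claim.

\smallskip
By the claim the intersection form of $H_n$ vanishes, so $H_n$ is the $0$-trace of a $2$-component link. Let $L_n$ be the mirror of that link. It is H-slice in $X_n\#r\cpb$.

Conversely, suppose that $L_n$ is H-slice in $Z$. Then $H_n$ embeds in $Z$ with null-homologous core. If $E$ is the exterior of the core, then $Z=E(\mu+n\lambda)$ and $b^+(E)=b^+(Z)>1$. The class $\lambda$ bounds a disk in $E$, so $E(\mu)$ has the same first homology as $Z$. Also $E(\mu)$ contains $G_0$, and with it the blocking surface $\Sigma$. Lemmas~\ref{L:block} and~\ref{L:divide} show that $n$ divides $\dv(Z)$.

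Finally, replace each $X_n$ by $X_n\#r\cpb$. This preserves all the conclusions of Theorem~\ref{T:R4}.
\end{proof}

\section{From closed manifolds to the ordering of exotic $\R^4$'s}\label{S:order}
We return to the manifolds $X_k$ of Section~\ref{S:proof}. The ball $B$ was built in the complement of the nucleus $N_3$, so we may take fiber sums along $F_3$ without disturbing $R_k$. This lets us use several primes at once.

\begin{lemma}\label{L:product}
For any positive integers $k_1,\ldots,k_r$, there is a closed simply connected $4$-manifold with $b^+>1$ and divisibility $k_1\cdots k_r$ that contains disjoint copies of $R_{k_1},\ldots,R_{k_r}$.
\end{lemma}
\begin{proof}
For $k_i\ge0$, let $Z(k_1,\ldots,k_r)$ be the fiber sum of $E(2)$, along $r$ regular fibers, with the manifolds $X_{k_i}$ along their tori $F_3$. It is simply connected, since each $X_{k_i}-F_3$ is. The manifold $Z(1,\ldots,1)$ is symplectic, so it has divisibility $1$. If some $k_i=0$, then $Z(k_1,\ldots,k_r)$ contains a blocking surface and has divisibility $0$. Now apply the second part of Lemma~\ref{L:divide} to one index at a time.
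\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:order}]
Let $R_S$ be the end sum~\cite{Gompf:infinite} of the $R_p$ for $p\in S$, with $R_\emptyset=\R^4$. Every compact subset of $R_S$ lies in a boundary connected sum of compact submanifolds of finitely many of these $R_p$. The submanifolds may be taken to be connected with connected boundary. Such a sum embeds in any connected $4$-manifold that contains disjoint copies of the $R_p$ involved, by joining the pieces along arcs. In particular, $S\subseteq S'$ implies $R_S\le R_{S'}$.

Conversely, suppose that $R_S\le R_{S'}$, and let $q\in S$. Then a compact neighborhood of $K_q$ embeds in $R_{S'}$. By the previous paragraph and Lemma~\ref{L:product}, it embeds in a closed simply connected manifold with $b^+>1$ and divisibility $p_1\cdots p_r$, for some $p_i\in S'$. By Theorem~\ref{T:R4}, $q$ divides this product. Hence $q\in S'$.
\end{proof}

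\end{document}
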